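# The Foiaş–Strătilă theorem for arbitrary Helson sets and for mixing processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Parreau proved that an ergodic stationary process is Gaussian if its spectral measure is continuous and carried by an independent Helson set. We remove the independence hypothesis. On any countable union of Helson sets the process is Gaussian conditionally on the Kronecker factor, and we determine exactly when Gaussianity itself is forced. We also construct, for every $\beta<1/2$, a covariance sequence of size $O(|n|^{-\beta})$ that forces every ergodic process having it to be Gaussian. The exponent $1/2$ is sharp. This answers Thouvenot's question on the Foiaş–Strătilă property in the mixing class. Finally, we obtain a mixing automorphism that is determined up to isomorphism by its spectrum.

## 1. Introduction

Let $G$ be a locally compact second countable abelian group with dual $\Gamma$. A *system* is a measure-preserving action $(T_g)$ on a standard probability space $(X,\mu)$, strongly continuous on $L^2$. Write $T_gf=f\circ T_g$. The spectral measure of $f\in L^2$ is defined by $\langle T_gf,f\rangle=\int\gamma(g)\,d\sigma_f(\gamma)$. The *Kronecker factor* $\mathcal Z$ is the $\sigma$-algebra generated by the eigenfunctions. A family of complex functions is *Gaussian* if its real and imaginary parts are jointly Gaussian.

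A nonzero continuous positive measure $\sigma$ is an *FS measure* if, in every ergodic system, every $f$ with $\sigma_f=\sigma$ generates a Gaussian process $(T_gf)$. A closed set $K\subset\Gamma$ is a *Helson set* with constant $\alpha>0$ if $\sup_g|\hat\tau(g)|\ge\alpha\|\tau\|$ for every complex measure $\tau$ on $K$.

### Previous results

Foiaş and Strătilă [FS] proved that continuous measures on Kronecker sets are FS. Lemańczyk, Parreau and Thouvenot [LPT, Corollary 10] determined when a sum of two mutually singular symmetric FS measures is FS.

The strongest result I know is Parreau's [Pa, Theorem 1]: continuous measures on *algebraically independent* Helson sets are FS. It gives mildly mixing examples, but the Helson condition excludes mixing. Two questions remained open.

* Can the FS property hold in the mixing class? This is Thouvenot's question; see [KL].
* For Helson sets, can independence be replaced by simplicity of the spectrum of the Gaussian system [Pa, §5.3]?

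### New results

We answer both questions affirmatively.

**Theorem A.** *Let the system be ergodic, and let $f\in L^2$ have spectral measure carried by a countable union of Helson sets. Then $(T_gf)$ is Gaussian conditionally on $\mathcal Z$. That is, every real linear combination $u$ of the functions $\operatorname{Re}T_gf$ and $\operatorname{Im}T_gf$ satisfies*
$$E(e^{iu}\mid\mathcal Z)=\exp\big(iE(u\mid\mathcal Z)-\tfrac12\operatorname{Var}(u\mid\mathcal Z)\big).$$
*In particular, if the system is weakly mixing, then $(T_gf)$ is Gaussian.*

Let $\tilde\sigma$ be the image of $\sigma$ under inversion, and put $\sigma^s=\sigma+\tilde\sigma$. Consider the condition
$$\sigma^s\perp\sigma^s*\delta_\gamma\quad\text{for every nontrivial }\gamma\in\Gamma.\tag{N}$$

**Corollary A′.** *A nonzero continuous positive measure carried by a countable union of Helson sets is FS if and only if it satisfies* (N). *Condition* (N) *holds if the measure is carried by an independent set. It also holds if the measure is symmetric and its Gaussian system has simple spectrum.*

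Thus Parreau's theorem is a special case. Our proof does not use it.

For the next two theorems, $G=\mathbb Z$ and $\Gamma=\mathbb T=\mathbb R/\mathbb Z$.

**Theorem B.** *For every $0<\beta<1/2$ there is a symmetric FS measure $\sigma$ on $\mathbb T$ with $\hat\sigma(n)=O(|n|^{-\beta})$. Moreover, in every ergodic system, the functions $f$ with $\sigma_f\ll\sigma$ are jointly Gaussian. For $\beta>1/2$, no FS measure has this decay.*

**Theorem C.** *There is a mixing Gaussian automorphism $T$ of a nonatomic probability space such that every automorphism spectrally isomorphic to $T$ is measure-theoretically isomorphic to $T$.*

We do not settle the endpoint $\beta=1/2$, nor Parreau's other question, on arbitrary independent sets.

Section 2 proves Theorem A and its corollary. Sections 3–5 prove Theorems B and C by a different method. Both parts use the following remark.

**Lemma 1.** *Suppose $\sigma$ satisfies* (N), *the system is ergodic, and $f$ is real with $\sigma_f\ll\sigma^s$. Then $E(f^2\mid\mathcal Z)=\|f\|_2^2$.*

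*Proof.* Let $e$ be a unimodular eigenfunction with nontrivial eigenvalue $\gamma$. Then $\sigma_{ef}=\sigma_f*\delta_\gamma\perp\sigma_f$, so $\int ef^2=0$. The eigenfunctions span a weak-$*$ dense subspace of $L^\infty(\mathcal Z)$. ∎

## 2. Helson sets

To prove Theorem A we may assume, as in [Pa], that $G$ is countable and discrete. Indeed, restriction to a countable dense subgroup $G_0$ preserves ergodicity and eigenfunctions. The continuous injection $\Gamma\to\hat G_0$ preserves spectral measures and compact Helson sets, and every Helson set is a countable union of compact ones.

We use these standard facts.

* $E(\cdot\mid\mathcal Z)$ is the projection onto the discrete part of the spectrum. Hence it is unchanged by passing to an extension.
* The orthogonal projection onto an invariant subspace decreases spectral measures and commutes with the spectral projections $\Pi_K$.
* Invariant functions on $X\times X$ are $\mathcal Z\otimes\mathcal Z$-measurable.
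* If $Y$ is weakly mixing and $X'$ is any system, invariant functions on $X'\times Y$ do not depend on the second coordinate.

In this section a *Gaussian system* is the shift on $Y=(\mathbb R^m)^G$, with a centered stationary Gaussian measure $\nu$ whose coordinates have continuous spectral measures. The trivial system is allowed. Such a system is weakly mixing, and $L^2(Y)=\bigoplus_{n\ge0}H_n$. Here $H_1$ is the closed span of the coordinates, and spectral measures in $H_n$ are absolutely continuous with respect to $\tau^{*n}$ for one continuous measure $\tau$ [CFS, Chapter 14].

We will approximate $f$, in ergodic extensions, by functions of a Gaussian factor and the Kronecker factor. The first lemma is classical; see [SV].

**Lemma 2.** *If $K$ is Helson and $\tau,\tau'$ are continuous probability measures, then $\tau*\tau'(K)=0$.*

*Proof.* Suppose $\tau*\tau'(K)=c>0$. Sample $x_1,\dots,x_n$ from $\tau$ and $y_1,\dots,y_n$ from $\tau'$, independently. By two applications of Jensen's inequality, all the products $x_jy_l$ lie in $K$ with probability at least $c^{n^2}$. They are almost surely distinct. The measure $\sum_{j,l}e^{2\pi ijl/n}\delta_{x_jy_l}$ then has norm $n^2$. Its Fourier transform is bounded by $n^{3/2}$, because the matrix $(e^{2\pi ijl/n})$ has norm $\sqrt n$. For large $n$ this contradicts the Helson inequality. ∎

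In Lemmas 3–5, $X$ is ergodic, $\pi:X\to Y$ is a factor map onto a Gaussian system, and $\mathcal A$ is the $\sigma$-algebra generated by $\pi$ and $\mathcal Z$. Since $Y$ is weakly mixing, $\pi$ is independent of $\mathcal Z$. We let $e$ range over an orthonormal basis of $L^2(\mathcal Z)$ consisting of eigenfunctions.

**Lemma 3.** *Let $f$ be real, with $\sigma_f$ continuous and carried by a countable union of Helson sets. Then $p=E(f\mid\mathcal A)$ has the form $\sum_e e\cdot(h_e\circ\pi)$ with $h_e\in H_1$. Consequently*
$$E(e^{ip}\mid\mathcal Z)=\exp\big(-\tfrac12E(p^2\mid\mathcal Z)\big).$$

*Proof.* The space $L^2(\mathcal A)$ is the orthogonal sum of the invariant spaces $e\cdot(H_n\circ\pi)$. The component of $f$ in such a space has spectral measure dominated by $\sigma_f$ and absolutely continuous with respect to a translate of $\tau^{*n}$. It vanishes for $n=0$ by continuity, and for $n\ge2$ by Lemma 2. So, conditionally on $\mathcal Z$, the function $p$ is a real element of $H_1$. ∎

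Disintegrate $\mu=\int\mu_y\,d\nu(y)$ over $\pi$. Let $\nu_\theta$ be the law of $(y\cos\theta+y'\sin\theta,\;y)$, where $y,y'$ are independent with law $\nu$. Define an invariant measure on $X\times X$ by
$$\lambda_\theta=\int\mu_{y_0}\otimes\mu_{y_1}\,d\nu_\theta(y_0,y_1).$$
The angle doubling in the next proof is modeled on Popa's malleability argument [Po].

**Lemma 4.** *Let $\theta$ be a right angle divided by $2^k$, where $k\ge0$. If $h,h'\in L^2(X)$ and $E(h\mid\mathcal A)=0$, then $\int(h\otimes h')\Psi\,d\lambda_\theta=0$ for every bounded invariant function $\Psi$.*

*Proof.* Under $\lambda_\theta$, the coordinates $x_0,x_1$ are conditionally independent given $\pi(x_0)$. So conditioning on $x_1$ and on the $\sigma$-algebra $\mathcal A$ in the first coordinate amounts to applying $E(\cdot\mid\mathcal A)$ in the first variable. Call $\Psi$ *centered* if this conditional expectation vanishes. The conditioning preserves invariance and annihilates $h\otimes h'$. It therefore suffices to show that every bounded invariant centered $\Psi$ is zero.

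For $k=0$ we have $\lambda_\theta=\mu\otimes\mu$, and the claim holds because $\Psi$ is $\mathcal Z\otimes\mathcal Z$-measurable.

Assume the claim for $2\theta$, and let $\Psi$ be bounded, invariant and centered for $\lambda_\theta$. Put $y_\pm=y\cos\theta\pm y'\sin\theta$. Each pair $(y_\pm,y)$ has law $\nu_\theta$. The pair $(y_+,y_-)$ has law $\nu_{2\theta}$ and determines $y$. Let
$$A_\pm:L^2(\mu_y)\to L^2(\mu_{y_\pm})$$
be the Hilbert–Schmidt operators with kernel $\Psi$. The kernel of $A_+A_-^*$ is
$$\Psi'(x_+,x_-)=\int\Psi(x_+,x)\overline{\Psi(x_-,x)}\,d\mu_y(x).$$
This function is bounded and invariant for $\lambda_{2\theta}$, and it is centered by Fubini's theorem. Hence $A_+A_-^*=0$ almost surely.

The kernel of $A_+^*A_+$ is
$$B(x,x',y')=\int\overline{\Psi(x_+,x)}\Psi(x_+,x')\,d\mu_{y_+}(x_+).$$
It is an invariant function on $(X\times_YX)\times Y$, where $X\times_YX$ carries the measure $\int\mu_y\otimes\mu_y\,d\nu$. By weak mixing of $Y$, it does not depend on $y'$. The kernel of $A_-^*A_-$ is $B(x,x',-y')$, so $A_+^*A_+=A_-^*A_-$. Therefore
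$$(A_+^*A_+)^2=A_+^*(A_+A_-^*)A_-=0,$$
and $\Psi=0$. ∎

For $\theta$ as in Lemma 4, put $a=\sqrt{\cos\theta}$. On the ergodic system $X\times Y$ define
$$W(x,y')=a\,\pi(x)+\sqrt{1-a^2}\,y'.$$
This is another factor map onto $Y$. Two conditionally independent copies of $\pi(x)$ given $W$ have correlation $a^2$, so
$$\|E(\Theta\mid W)\|_2^2=\int\Theta\otimes\bar\Theta\,d\lambda_\theta\qquad(\Theta\in L^2(X)).\tag{1}$$

**Lemma 5.** *Let $h\in L^2(X)$ satisfy $\|h\|_2=1$ and $E(h\mid\mathcal A)=0$. Suppose $\sigma_h$ is carried by a Helson set with constant $\alpha$. Then some ergodic extension of $X\times Y$ contains a Gaussian process $N=(T_gN_0)$, independent of $W$, with $\sigma_{N_0}=\sigma_h$ and $|\langle N_0,h\rangle|\ge\alpha/3$.*

*Proof.* Let $(\Phi_n)$ be a Følner sequence, and let $\mathrm{Av}_n$ denote the ergodic average over $\Phi_n$. Let $(\xi_g)$ be independent standard complex Gaussians, and write $\mathbf E$ for expectation over them. Put
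$$h_n=|\Phi_n|^{-1/2}\sum_{g\in\Phi_n}\xi_gT_gh,\qquad m_n(\gamma)=|\Phi_n|^{-1/2}\sum_{g\in\Phi_n}\xi_g\gamma(g).$$
For finitely supported $c:G\to\mathbb Q[i]$, put $h^c=\sum c_gT_gh$ and $\Theta_{n,c}=\exp(i\operatorname{Re}\sum c_gT_gh_n)$. Then
$$\mathbf E\,\Theta_{n,c}=\exp\big(-\tfrac14\mathrm{Av}_n|h^c|^2\big),$$
$$\mathbf E\,\Theta_{n,c}\otimes\bar\Theta_{n,c}=\exp\big(-\tfrac14\mathrm{Av}_n|h^c\otimes1-1\otimes h^c|^2\big).$$
By the $L^1$ mean ergodic theorem and Lemma 4, these converge to $e^{-\|h^c\|_2^2/4}$ in $L^1(\mu)$ and to $e^{-\|h^c\|_2^2/2}$ in $L^1(\lambda_\theta)$, respectively. By (1),
$$\mathbf E\,\big\|E(\Theta_{n,c}\mid W)-e^{-\|h^c\|_2^2/4}\big\|_2^2\longrightarrow0.\tag{2}$$

Let $I_n=\int|m_n|\,d\sigma_h$. We have $\mathbf EI_n=\mathbf E|\xi_0|>0.88$ and $\mathbf EI_n^2\le\mathbf E\|h_n\|_2^2=1$. By Cauchy–Schwarz, $I_n\ge1/2$ with probability at least $0.14$. Also $\|h_n\|_2^2>10$ with probability at most $0.1$.

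There are countably many $c$. We can therefore fix, for each $n$, a realization of $\xi$ with $I_n\ge1/2$ and $\|h_n\|_2^2\le10$, in such a way that the norm in (2) tends to zero for every $c$.

The Helson inequality for the measure $m_n\sigma_h$ gives $g_n\in G$ such that $u_n=T_{g_n}h_n$ satisfies $|\langle u_n,h\rangle|\ge\alpha/3$. Replacing $h_n$ by $u_n$ does not change the norm in (2), since $W$ generates an invariant $\sigma$-algebra.

Consider the laws of $(x,y',(T_gu_n(x))_g)$ on $X\times Y\times\mathbb C^G$. They are invariant, have the fixed marginal $\mu\otimes\nu$, and are tight in the last coordinate, which we call $N$. A subsequence converges to an invariant probability measure, against all test functions $b(x,y')\varphi(N)$ with $b\in L^1$ and $\varphi$ bounded and continuous. In the limit,
$$E\Big(\exp\big(i\operatorname{Re}\textstyle\sum c_gN_g\big)\,\Big|\,W\Big)=e^{-\|h^c\|_2^2/4}.$$
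So $N$ is Gaussian, is independent of $W$, and has spectral measure $\sigma_h$. This measure is continuous because $E(h\mid\mathcal Z)=0$. The bound on $\|u_n\|_2$ and truncation give $|\langle N_0,h\rangle|\ge\alpha/3$.

The law of $(x,y')$ and the law of $(W,N)$ are ergodic. Almost every ergodic component of the limit therefore has the same two laws. A positive-measure set of components also satisfies $|\langle N_0,h\rangle|\ge\alpha/3$, and we take one of them. ∎

**Proof of Theorem A.** The spectral measure of $u$ is again carried by a countable union of Helson sets. Subtracting $E(u\mid\mathcal Z)$, it suffices to prove
$$E(e^{if}\mid\mathcal Z)=\exp\big(-\tfrac12E(f^2\mid\mathcal Z)\big)\tag{3}$$
for real $f$ with $\sigma_f$ continuous and carried by $\bigcup_jK_j$, where each $K_j$ is Helson.

Let $d$ be the infimum of $\|f-E(f\mid\mathcal A)\|_2$ over all ergodic extensions and all their Gaussian factors. By Lemma 3, the $L^1$ distance between the two sides of (3) is at most $(1+\|f\|_2)d$. So it suffices to show $d=0$.

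Suppose $d>0$. Choose $m$ with $\sigma_f(\Gamma\setminus\bigcup_{j\le m}K_j)\le d^2/2$. Let $\alpha$ be a common Helson constant for $K_1,\dots,K_m$.

Take any ergodic extension and any Gaussian factor $\pi$ of it. Put $p=E(f\mid\mathcal A)$ and $r=f-p$. Since $\sigma_r\le\sigma_f$ and $\|r\|_2\ge d$, some $j\le m$ satisfies $\|\Pi_{K_j}r\|_2^2\ge d^2/(2m)$. Apply Lemma 5 to the normalization of $\Pi_{K_j}r$. As $\sigma_{N_0}$ is carried by $K_j$, we have $\langle r,N_0\rangle=\langle\Pi_{K_j}r,N_0\rangle$. Hence, for a suitable scalar $z$,
$$\|r-zN_0\|_2^2\le\|r\|_2^2-\frac{\alpha^2d^2}{18m}.$$

With the notation of Lemma 3, let $p'=\sum_ee\cdot(h_e\circ W)$. Then $\|p-p'\|_2^2=2(1-a)\|p\|_2^2$. The pair $(W,N)$ is a Gaussian factor of the new extension, and $p'+zN_0$ is measurable with respect to this factor and the Kronecker factor. Therefore
$$d\le\Big(\|r\|_2^2-\frac{\alpha^2d^2}{18m}\Big)^{1/2}+\sqrt{2(1-a)}\,\|f\|_2.$$
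Letting $\theta\to0$, so that $a\to1$, and then $\|r\|_2\to d$, gives a contradiction. ∎

**Proof of Corollary A′.** If (N) holds, Theorem A and Lemma 1 show that $\sigma$ is FS.

Suppose (N) fails. Then there are a nontrivial $\gamma$ and a measure $0\ne\tau\le\sigma/2$ such that $\tau'*\delta_\gamma\le\sigma/2$, where $\tau'$ is $\tau$ or $\tilde\tau$. Take independent circular complex Gaussian processes generated by functions $h$ and $k$, with spectral measures $\tau$ and $\sigma-\tau-\tau'*\delta_\gamma$. Let $h'=h$ or $h'=\bar h$, according to the choice of $\tau'$. Form the product with an ergodic rotation having a unimodular eigenfunction $e$ of eigenvalue $\gamma$.

The product is ergodic, and $f=h+eh'+k$ has spectral measure $\sigma$. Given $e$, the function $\operatorname{Re}f$ is centered Gaussian with the nonconstant variance $\frac12(|1+e|^2\|h\|_2^2+\|k\|_2^2)$. Its fourth moment therefore exceeds three times its squared variance. So $\sigma$ is not FS.

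Now let $\sigma$ be carried by an independent set $K$, let $K^s=K\cup K^{-1}$, and let $\gamma$ be nontrivial. By independence, any two representations $\gamma=x^{\pm1}y^{\pm1}$ with $x,y\in K$ share an element of $K$. Thus $K^s\cap\gamma K^s$ is finite, and (N) follows from continuity.

Finally, let $\sigma$ be symmetric with simple Gaussian spectrum. Simplicity on $H_2$ means that $(x,y)\mapsto xy$ is injective, up to order, on a set of full $\sigma\otimes\sigma$-measure. If (N) failed, there would be $0\ne\tau\le\sigma$ and a nontrivial $\gamma$ with $\tau*\delta_\gamma\le\sigma$. For $\tau\otimes\tau$-almost every $(x,y)$, the pairs $(x,\gamma y)$ and $(\gamma x,y)$ would contradict this injectivity. ∎

## 3. A central limit theorem on finite cyclic groups

Let $M$ be an odd prime. We use the following notation on $\mathbb Z_M$.

* $\mathbb E$ is the average over $\mathbb Z_M$, and norms of functions refer to it.
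* $e_x(n)=e^{2\pi ixn/M}$ and $\hat F(x)=\mathbb E\,F\bar e_x$.
* $\operatorname{sp}F$ is the support of $\hat F$, and $P_EF=\sum_{x\in E}\hat F(x)e_x$.

**Definition.** Let $D\ge1$ and $\kappa>0$. A set $A\subset\mathbb Z_M$ is *$(D,\kappa)$-thin* if the following hold.

* **(T1)** $|A\cap(B+Q)|\le D(|B|+|Q|)$ for all $B,Q\subset\mathbb Z_M$ with $|Q|\le M^\kappa$.
* **(T2)** Let $s\ge1$ and $d\in\mathbb Z_M$, and let $U$ be real with $|\operatorname{sp}U|\le s$ and $\|\hat U\|_\infty\le1$. Then some set $E$ with $|E|\le Ds$ satisfies $\|P_{A\setminus E}(e_de^{iU})\|_2\le DM^{-\kappa/2}$.

Subsets, translates and reflections of a thin set are thin with the same parameters. A union of $m$ such sets is $(mD,\kappa)$-thin.

The next lemma is a union bound of the kind used for random $\Lambda(p)$ sets [B1].

**Lemma 6.** *Fix $0<\kappa\le1/2$. Include each point of $\mathbb Z_M$ in $A$ independently with probability $p\le M^{-2\kappa}$. Then $A$ is $(8/\kappa,\kappa)$-thin with probability tending to one as $M\to\infty$.*

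*Proof.* Put $D=8/\kappa$. Let $s\ge1$ be an integer, and let $\omega:\mathbb Z_M\to[0,1]$ satisfy $\sum\omega\le sM^\kappa$. By convexity, $M^{\kappa\omega}\le1+M^\kappa\omega$. Hence the expectation of $M^{\kappa\sum_A\omega}$ is at most $e^s$, and
$$\mathbf P\Big(\sum_{x\in A}\omega(x)>Ds\Big)\le e^sM^{-8s}.$$
Apply this to two families of weights:

* $1_{B+Q}$, where $|B|+|Q|=s$ and $|Q|\le M^\kappa$;
* $\min(1,sM^\kappa|\hat g|^2)$, where $g=e_d\exp(i\operatorname{Re}\sum_{l\le s}c_le_{x_l})$ with $c_l\in M^{-2}\mathbb Z[i]$ and $|c_l|\le1$.

For large $M$ there are at most $(2M)^s+M(9M^5)^s\le M^{7s}$ such weights. So, with probability $1-o(1)$, we have $\sum_A\omega\le Ds$ for all $s$ and all these weights. This gives (T1).

For a weight of the second kind, take $E=\{x\in A:\omega(x)=1\}$. Then $|E|\le Ds$ and $\|P_{A\setminus E}g\|_2^2\le DM^{-\kappa}$. By rounding coefficients, every function $e_de^{iU}$ in (T2) is uniformly within $2/M$ of such a $g$. This gives (T2). ∎

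A *smoothing* is a convolution operator $S$ whose kernel is nonnegative with mean one. Its *rank* is the number of nonzero Fourier coefficients of the kernel.

**Proposition 7.** *Fix $D$ and $\kappa$. Let $M\to\infty$ along a sequence of primes. For each $M$, let $A\subset\mathbb Z_M\setminus\{0\}$ be symmetric and $(D,\kappa)$-thin, and let $F$ be real with*
$$\operatorname{sp}F\subset A,\qquad\|F\|_2\le1,\qquad\rho:=\|\hat F\|_\infty\to0.$$
*Then for every $\eta>0$ there are smoothings $S$, of rank bounded independently of $M$, such that*
$$\limsup_{M\to\infty}\big|\mathbb E\,e^{iF}-\mathbb E\,e^{-S(F^2)/2}\big|\le\eta.$$

The proof estimates the error in a Gaussian integration by parts formula, as in Stein's method. We show that this error is essentially unchanged, up to a scalar factor, when $F$ is replaced by a sparse random sample of its terms, as in Maurey's empirical method [Pi]. By (T2), the error is then concentrated on too few frequencies to matter.

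*Proof.* Fix $\delta=2^{-J}$ with $J\ge1$, and then $\varepsilon\in(0,1)$. Constants $C$ depend only on $D$. Constants $C_\delta$ depend only on $D$ and $\delta$. Terms $o(1)$ tend to zero as $M\to\infty$ with $\delta,\varepsilon$ fixed, uniformly in all other choices.

**Step 1: the smoothing.** Suppose $|Q|\le q\le M^\kappa$. Then at most $q^3$ points $x$ satisfy $|A\cap(x+Q)|>2D$. Otherwise we could greedily choose $q$ of them with pairwise disjoint sets $x+Q$, contradicting (T1).

Define
$$w(y)=\sum_x|\hat F(x)|^2\,1_A(x+y).$$
It follows that $\sum_{y\in Q}w(y)\le2D+q^4\rho^2$. Hence $\mathcal D=\{y:w(y)>\varepsilon\}$ has fewer than $\lceil3D/\varepsilon\rceil$ elements for large $M$.

Let $\zeta$ be the law of $\sum_{y\in\mathcal D}n_yy$, where the $n_y$ are independent and uniform on $\{1,\dots,\lceil1/\varepsilon\rceil\}$. Let $S$ be convolution with $|\sum_z\sqrt{\zeta(z)}\,e_z|^2$. Its multiplier is
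$$\vartheta(y)=\sum_z\sqrt{\zeta(z)\zeta(z+y)}.$$
This function is even, takes values in $[0,1]$, and is at least $1-\varepsilon$ on $\mathcal D$. From now on $Q$ denotes its support, whose size is bounded in terms of $D$ and $\varepsilon$. We have
$$(1-\vartheta)^2w\le\varepsilon.\tag{4}$$

Delete from $F$ the frequencies $x$ with $|A\cap(x+Q)|>2D$. They form a symmetric set of at most $|Q|^3$ points. The deletion changes $F$ in $L^2$, and hence both averages in the proposition, by $o(1)$. It also decreases $w$. So we may assume (4) together with
$$|A\cap(x+Q)|\le2D\qquad(x\in\operatorname{sp}F).$$
Then $\sum_{y\in Q}w(y)\le2D$. Moreover, if $\operatorname{sp}u\subset\operatorname{sp}F$ and $\|g\|_2\le1$, then
$$\|P_A(u\,Sg)\|_2^2\le2D\|u\|_2^2,\qquad|\operatorname{sp}P_A(u\,Sg)|\le2D|\operatorname{sp}u|.\tag{5}$$
The first bound follows by summing the Cauchy–Schwarz estimate $|\widehat{u\,Sg}(x)|^2\le\sum_{y\in Q}|\hat u(x-y)|^2$ over $x\in A$.

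**Step 2: interpolation.** List $\operatorname{sp}F$ as $\pm x_1,\pm x_2,\dots$, with $|\hat F(x_l)|$ nonincreasing. Put
$$v_l=2\operatorname{Re}(\hat F(x_l)e_{x_l}),\qquad u_j=\sum_{2^j\le l<2^{j+1}}v_l,\qquad b_j=2^{(j+1)/2}|\hat F(x_{2^j})|.$$
Here $0\le j<n$, where $n\le\log_2M$, and indices $l$ beyond the end of the list are omitted. By monotonicity, $b_j^2\le2\|u_{j-1}\|_2^2$ for $j\ge1$, and
$$\|u_j\|_2\le b_j,\qquad\|\hat u_j\|_\infty\le2^{-j/2}b_j,\qquad\sum_jb_j^2\le3.\tag{6}$$

For $t\in[j,j+1]$ define
$$F_t=u_0+\dots+u_{j-1}+(t-j)u_j,\qquad\psi_t=\exp\big(\tfrac12S(F_t^2-F^2)\big),$$
and $I(t)=\mathbb E\,\psi_te^{iF_t}$. We must bound $|I(n)-I(0)|$.

We have $|\widehat{F_t^2}(y)|\le\sum_x|\hat F(x)||\hat F(y-x)|\le w(y)$. Expanding the exponential gives
$$|\hat\psi_t|\le\sum_{m\ge0}(1_Qw)^{*m}/m!.$$
This majorant does not depend on $t$, and its sum is at most $e^{2D}$.

For $d\in\mathbb Z_M$ put
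$$g_{t,d}=e_de^{iF_t},\qquad R_{t,d}=P_A(g_{t,d}-iF_t\,Sg_{t,d}).$$
Since $\vartheta$ is even and $A$ is symmetric, for $j<t<j+1$ we have
$$I'(t)=\mathbb E\big[\psi_te^{iF_t}\big(iu_j+S(F_tu_j)\big)\big]=i\sum_d\hat\psi_t(d)\,\mathbb E[u_jR_{t,d}].$$
Consequently there are a single $d$ and points $t_j\in[j,j+1]$ such that
$$|I(n)-I(0)|\le e^{2D}\sum_j|\mathbb E[u_jR_j]|,\qquad R_j:=R_{t_j,d}.\tag{7}$$
Write $g_j=g_{t_j,d}$. By (5), $\|R_j\|_2\le C$. The terms with $j<J$ therefore contribute $o(1)$.

**Step 3: sampling.** Fix $j\ge J$. Let $L$ be the set of indices $l$ with $2^{j-J}\le l<2^{j+1}$. Write
$$F_{t_j}=F_{j-J}+\sum_{l\in L}v_l',\qquad v_l'=2\operatorname{Re}(a_le_{x_l}),\qquad|a_l|\le|\hat F(x_l)|.$$
Put $B_j^2=\sum_{r=j-J}^jb_r^2$ and $V=2\sum_{l\in L}|a_l|^2$, so that $V\le\min(1,B_j^2)$. Define
$$w_j(y)=\sum_{l\in L}|a_l|^2\big(1_A(y+x_l)+1_A(y-x_l)\big).$$
Then
$$w_j\le\min(w,B_j^2),\qquad\sum_jw_j\le(J+1)w,\qquad\sum_jB_j^2\le3(J+1).\tag{8}$$

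Let $(\xi_l)_{l\in L}$ be independent, equal to $1/\delta$ with probability $\delta$ and to $0$ otherwise. They have mean $1$ and variance $\tau=1/\delta-1$. Write $\mathbf E$ for expectation over them. Set
$$F^\xi=F_{j-J}+\sum_{l\in L}\xi_lv_l',\qquad g_j^\xi=e_de^{iF^\xi},\qquad c=e^{-\tau V/2}\ge e^{-1/(2\delta)},$$
$$R^\xi=P_A(g_j^\xi-icF^\xi Sg_j),\qquad\Omega_j=\mathbf E\sum_y|\widehat{g_j^\xi}(y)|^2(1-\vartheta(y))^2w_j(y).$$
We claim that
$$\mathbf E\|R^\xi-cR_j\|_2^2\le C_\delta\Omega_j+o(1)B_j^2.\tag{9}$$

*The mean.* We have $\mathbf Eg_j^\xi=g_j\prod_l\mathbf Ee^{i(\xi_l-1)v_l'}$. By Taylor's formula, the product differs pointwise from $\exp(-\frac\tau2\sum_lv_l'^2)$ by at most $C_\delta\sum_l|a_l|^3$. Also
$$\sum_lv_l'^2-V=2\operatorname{Re}\sum_la_l^2e_{2x_l}$$
has $L^2$ norm at most $\rho\sqrt V$, because the frequencies $\pm2x_l$ are distinct. Since $\mathbf EF^\xi=F_{t_j}$, we obtain
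$$\|\mathbf ER^\xi-cR_j\|_2\le\|\mathbf Eg_j^\xi-cg_j\|_2\le C_\delta\,\rho\sqrt V.\tag{10}$$

*The variance.* For a Hilbert-space-valued function $\Phi$ of $\xi$, let $\Delta_l\Phi$ be its value at $\xi_l=1/\delta$ minus its value at $\xi_l=0$. The Efron–Stein inequality gives
$$\mathbf E\|\Phi-\mathbf E\Phi\|^2\le\sum_l\mathbf E\|\Delta_l\Phi\|^2.$$
Pointwise, $\Delta_lg_j^\xi=i\delta^{-1}v_l'g_j^\xi$ up to an error of modulus at most $C_\delta|a_l|^2$. By Efron–Stein and Parseval, each Fourier coefficient of $g_j^\xi$ has variance at most $C_\delta\rho^2$. Together with (10), this gives
$$\mathbf E\|S(g_j^\xi-cg_j)\|_2^2\le C_\delta|Q|\rho^2=o(1).\tag{11}$$

Up to an error of norm at most $C_\delta|a_l|^2$,
$$\Delta_lR^\xi=\frac i\delta P_A\big(v_l'(g_j^\xi-Sg_j^\xi)\big)+\frac i\delta P_A\big(v_l'\,S(g_j^\xi-cg_j)\big).$$
Sum the expected squared norms over $l$. For any function $\phi$,
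$$\sum_l\|P_A(v_l'\phi)\|_2^2\le2\sum_y|\hat\phi(y)|^2w_j(y).$$
So the first terms contribute at most $C_\delta\Omega_j$. The second terms contribute $o(1)B_j^2$, by (8) and (11). The errors contribute at most $C_\delta\rho^2B_j^2$. With (10), this proves (9).

*Choice of a sample.* By Markov's inequality, some $\xi$ has at most $6\delta2^j$ nonzero coordinates and makes $\|R^\xi-cR_j\|_2^2$ at most three times its expectation. For this $\xi$,
$$|\operatorname{sp}F^\xi|\le14\delta2^j,\qquad\|\widehat{F^\xi}\|_\infty\le\rho/\delta\le1$$
when $M$ is large. By (T2) and (5), there is a set $E_j$ with $|E_j|\le C\delta2^j$ and $\|P_{A\setminus E_j}R^\xi\|_2\le DM^{-\kappa/2}$. Dividing by $c$ gives
$$\|P_{A\setminus E_j}R_j\|_2\le C_\delta\big(\Omega_j^{1/2}+M^{-\kappa/2}\big)+o(1)B_j.\tag{12}$$

**Step 4: frequencies outside $E_j$.** By (8), we can greedily partition $\{J,\dots,n-1\}$ into at most $C_\delta\varepsilon^{-1/2}$ intervals, each of which is a singleton or satisfies $\sum B_j^2\le\sqrt\varepsilon$. For a singleton, $\Omega_j\le\varepsilon$ by (4) and (8).

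Let $\mathcal I$ be an interval of the second kind, with first element $r$. For $j\in\mathcal I$,
$$\mathbf E\|g_j^\xi-g_{r,d}\|_2^2\le\tau B_j^2+\|F_{t_j}-F_r\|_2^2\le\sqrt\varepsilon/\delta.$$
Using (4) and (8) again,
$$\sum_{j\in\mathcal I}\Omega_j\le2\sum_y|\widehat{g_{r,d}}(y)|^2(1-\vartheta(y))^2\sum_{j\in\mathcal I}w_j(y)+\frac{2\sqrt\varepsilon}\delta\sum_{j\in\mathcal I}B_j^2\le C_\delta\varepsilon.$$
Thus $\sum_j\Omega_j\le C_\delta\sqrt\varepsilon$. From (6), (12) and Cauchy–Schwarz,
$$\sum_{j\ge J}|\mathbb E[u_jP_{A\setminus E_j}R_j]|\le C_\delta\varepsilon^{1/4}+o(1).\tag{13}$$

**Step 5: frequencies in $E_j$.** Telescope $R_j=P_Ae_d+\sum_{r=0}^jR_j^{(r)}$, where, with $r'=\min(r+1,t_j)$,
$$R_j^{(r)}=P_A\big(g_{r',d}-g_{r,d}-i(F_{r'}-F_r)Sg_j\big).$$
By (5) and (6), $\|R_j^{(r)}\|_2\le Cb_r$. By (T2) and (5), the part of $R_j^{(r)}$ outside some set of at most $C2^r$ frequencies has norm at most $2DM^{-\kappa/2}$. Hence
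$$\sum_{x\in E_j}|\hat R_j(x)|\le1+C\sum_{r\le j}b_r\min(2^r,\delta2^j)^{1/2}+Cn2^{j/2}M^{-\kappa/2}.$$
Multiply by $\|\hat u_j\|_\infty\le\min(\rho,2^{-j/2}b_j)$ and sum over $j$. The first and last terms contribute $o(1)$. Since $\sum_jb_jb_{j-m}\le3$ for each $m\ge0$, we get
$$\sum_{j\ge J}|\mathbb E[u_jP_{E_j}R_j]|\le C\sum_{m\ge0}\min(2^{-m},\delta)^{1/2}+o(1)\le CJ2^{-J/2}+o(1).\tag{14}$$

Combining (7), (13) and (14),
$$\limsup|I(n)-I(0)|\le CJ2^{-J/2}+C_\delta\varepsilon^{1/4}.$$
Choose $J$ large and then $\varepsilon$ small. ∎

## 4. Construction of the measures

Write $\|t\|$ for the distance from $t\in\mathbb T$ to $0$. We use the standard infinite product construction of measures with Fourier decay; compare [Ka].

**Proposition 8.** *Let $0\le\beta<1/2$. There are constants $D,\kappa$, primes $M_k\to\infty$, $(D,\kappa)$-thin sets $A_k\subset\mathbb Z_{M_k}$, and a nonzero positive measure $\sigma_0$ carried by*
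$$K=\bigcap_kK_k,\qquad K_k=\{t:\operatorname{dist}(t,A_k/M_k)\le1/M_k\},$$
*such that $\hat\sigma_0(n)=o(|n|^{-\beta})$ and $\sigma_0$ satisfies* (N). *If $\beta=0$, then $K$ can be taken independent over $\mathbb Z$.*

*Proof.* If $\beta>0$, let all $a_k$ equal one fixed number in $(0,1-2\beta)$. If $\beta=0$, let $a_k=1-1/(2k)$. Put $\kappa=\frac12\inf_ka_k$ and $D=8/\kappa$.

Fix $k$ and $\eta>0$, and choose $A\subset\mathbb Z_M$ at random with density $p=M^{-a_k}$. With probability tending to one as the prime $M\to\infty$, the set $A$ is $(D,\kappa)$-thin and has the following properties.

* **(R1)** $|A|\ge pM/2$, and $|\sum_{x\in A}e^{2\pi inx/M}|\le C\sqrt{pM\log M}$ for all $n\not\equiv0\pmod M$.
* **(R2)** Each equation $x-x'=d$ with $d\ne0$, and each equation $x+x'=d$, has at most $\eta|A|$ solutions in $A^2$.
* **(R3)** If $\beta=0$, no sum $\sum_{l=1}^jn_lx_l$, with $1\le j\le k$, $0<|n_l|\le k$ and distinct $x_l\in A$, lies in $[-k^2,k^2]$ modulo $M$.

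Thinness is Lemma 6, and (R1) is Bernstein's inequality. For (R2), the pairs solving one equation split into at most three matchings and at most one diagonal pair. In a matching, the number of pairs contained in $A$ is binomial with mean at most $p^2M$. For fixed $\eta'>0$ it exceeds $\eta'pM$ with probability at most $(ep/\eta')^{\eta'pM}=o(1/M)$, so a union bound applies. For (R3), the expected number of violations is $O_k((pM)^k/M)=O_k(M^{-1/2})$.

Given such an $A$, define the probability density
$$\phi(t)=\frac M{|A|}\sum_{x\in A}(1-M\|t-x/M\|)_+.$$
For $n\ne0$,
$$\hat\phi(n)=\Big(\frac{\sin(\pi n/M)}{\pi n/M}\Big)^2\frac1{|A|}\sum_{x\in A}e^{-2\pi inx/M},$$
which vanishes when $M$ divides $n$. Put $[u]_\beta=\sup_n(1+|n|)^\beta|\hat u(n)|$. By (R1),
$$[\phi-1]_\beta\le CM^\beta\sqrt{\log M/(pM)}\longrightarrow0.$$

We now choose $M_k$, $A_k$ and the corresponding $\phi_k$ inductively. Put $\varrho_0=1$ and $\varrho_k=\phi_1\cdots\phi_k$. At stage $k$, also fix a smooth $\chi_k$ with $1_{K_k}\le\chi_k\le1$, vanishing outside the $2/M_k$-neighborhood of $A_k/M_k$.

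The sum $\sum_n(1+|n|)^\beta|\hat\varrho_{k-1}(n)|$ is finite, and $[\varrho_k-\varrho_{k-1}]_\beta$ is at most this sum times $[\phi_k-1]_\beta$. Take $\eta=(7k\|\varrho_{k-1}\|_\infty)^{-1}$, and choose $M_k>M_{k-1}$ so large that
$$[\varrho_k-\varrho_{k-1}]_\beta\le\frac{2^{-k-1}}{\max(1,\|\hat\chi_1\|_{\ell^1},\dots,\|\hat\chi_{k-1}\|_{\ell^1})}.\tag{15}$$
Then $\varrho_k\,dt$ converges weakly, and in the norm $[\cdot]_\beta$, to a positive measure $\sigma_0$ on $K$ of mass at least $1/2$. Each $\hat\varrho_k(n)$ is $o(|n|^{-\beta})$, so the same holds for $\hat\sigma_0(n)$.

Let $t\ne0$, and take $k$ with $3/M_k<\|t\|$. The bump of $\phi_k$ at $x/M_k$ contributes to $\int\chi_k(\pm(s-t))\phi_k(s)\,ds$ only if $\|(x\mp x')/M_k-t\|\le3/M_k$ for some $x'\in A_k$. This leaves at most seven values of $x\mp x'$, all nonzero. By (R2), the integral is at most $7\eta$. Using (15),
$$\sigma_0(t\pm K)\le\int\chi_k(\pm(s-t))\,d\sigma_0(s)\le\frac1k+2^{-k}.$$
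Hence $\sigma_0(t\pm K)=0$ for every $t\ne0$, which implies (N).

Finally, let $\beta=0$. Suppose distinct points of $K$ satisfy a relation with nonzero integer coefficients. Approximating them by points of $A_k/M_k$ contradicts (R3) for large $k$. ∎

## 5. Proofs of Theorems B and C

We use Bourgain's uniform Wiener–Wintner theorem ([B2]; see also [As, Chapter 2]). If $T$ is ergodic, $\varphi\in L^1$ and $E(\varphi\mid\mathcal Z)=0$, then for almost every $x$,
$$\sup_{t\in\mathbb T}\Big|\frac1M\sum_{n=0}^{M-1}\varphi(T^nx)e^{-2\pi int}\Big|\longrightarrow0.\tag{16}$$
The $L^1$ statement follows from the one for bounded functions by approximation and Birkhoff's theorem.

**Proposition 9.** *Let $\sigma=\sigma_0+\tilde\sigma_0$, with $\sigma_0$ as in Proposition 8. In every ergodic system, the functions $f$ with $\sigma_f\ll\sigma$ are jointly Gaussian.*

*Proof.* These functions form an invariant linear space closed under conjugation. It suffices to prove
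$$\int e^{if}\,d\mu=e^{-v/2}$$
for each real $f$ in this space with $v=\|f\|_2^2<1$. Indeed, a Gaussian law is determined by its characteristic function near zero.

The measure $\sigma$ is continuous because $\hat\sigma(n)\to0$. So $E(f\mid\mathcal Z)=0$. By Lemma 1, also $E(f^2-v\mid\mathcal Z)=0$.

For $x\in X$, define a function on $\mathbb Z_{M_k}$ by $U_k(n)=f(T^nx)$ for $0\le n<M_k$. By Birkhoff's theorem and (16), for almost every $x$,
$$\|U_k\|_2^2\to v,\quad\mathbb Ee^{iU_k}\to\int e^{if}d\mu,\quad\|\hat U_k\|_\infty\to0,\quad\|\widehat{U_k^2-v}\|_\infty\to0.\tag{17}$$

Fix an integer $L\ge1$. The set
$$A_k'=\big((A_k\cup-A_k)+\{-L,\dots,L\}\big)\setminus\{0\}$$
is symmetric and $((4L+2)D,\kappa)$-thin. Put $F_k=P_{A_k'}U_k$. By the spectral theorem,
$$\int|\hat U_k(y)|^2\,d\mu\le\int\frac{d\sigma_f(t)}{4M_k^2\|t-y/M_k\|^2}.$$
If $t\in K\cup-K$ and $y\notin A_k'\cup\{0\}$, then $M_k\|t-y/M_k\|\ge L$. Summing over these $y$, and using the mean ergodic theorem for $y=0$, gives
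$$\int\|U_k-F_k\|_2^2\,d\mu\le\frac1L+o(1).$$
By Fatou's lemma, we can fix an $x$ satisfying (17) and a subsequence along which $\|U_k-F_k\|_2^2\le2/L$.

Proposition 7 applies to $F_k$ along this subsequence. Given $\eta>0$, let $S_k$ be the smoothings it provides. They are $L^1$ contractions of bounded rank, so by (17),
$$\|S_k(F_k^2)-v\|_1\le\|F_k^2-U_k^2\|_1+\operatorname{rank}(S_k)\,\|\widehat{U_k^2-v}\|_\infty\le2\sqrt{2/L}+o(1).$$
Now $S_k(F_k^2)\ge0$, and $s\mapsto e^{-s/2}$ is $\frac12$-Lipschitz on $[0,\infty)$. Also $|\mathbb Ee^{iU_k}-\mathbb Ee^{iF_k}|\le\sqrt{2/L}$. Therefore
$$\Big|\int e^{if}\,d\mu-e^{-v/2}\Big|\le2\sqrt{2/L}+\eta.$$
Since $L$ and $\eta$ are arbitrary, the proposition follows. ∎

**Proof of Theorem B.** Existence follows from Propositions 8 and 9.

Suppose instead that $\sigma\ne0$ and $\hat\sigma(n)=O(|n|^{-\beta})$ with $\beta>1/2$. Then $\sigma$ is absolutely continuous. So it is the spectral measure of a moving average $f=\sum c_n\epsilon_n$ of independent random signs, with $(c_n)\in\ell^2$. The underlying Bernoulli shift is ergodic. The fourth cumulants of $\operatorname{Re}f$ and $\operatorname{Im}f$ are $-2\sum(\operatorname{Re}c_n)^4$ and $-2\sum(\operatorname{Im}c_n)^4$, which do not both vanish. Hence $\sigma$ is not FS. ∎

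**Proof of Theorem C.** Take $\beta=0$ in Proposition 8. Let $T$ be the shift of the real Gaussian process with spectral measure $\sigma=\sigma_0+\tilde\sigma_0$. It is mixing because $\hat\sigma(n)\to0$.

The rest is the classical argument used for Kronecker sets. For $\sigma^{\otimes n}$-almost every tuple, the entries are, up to sign, distinct points of $K$. By independence, their sum determines $n$ and the tuple up to order. So the spaces $H_n$ have simple and mutually singular spectra, and $T$ has simple spectrum.

Let $T'$ be spectrally isomorphic to $T$. Then $T'$ is ergodic, has simple spectrum, and has a vector $h$ with $\sigma_h=\sigma$. Since $\sigma_{\bar h}=\sigma$, simplicity puts $\bar h$ in the cyclic space of $h$. Write $\operatorname{Re}h=u(T')h$ and $\operatorname{Im}h=v(T')h$, where $u,v\in L^2(\sigma)$ and $u+iv=1$.

For all but countably many real $c$, we have $u+cv\ne0$ almost everywhere. For such a $c$, the real function $f_0=\operatorname{Re}h+c\operatorname{Im}h$ has spectral measure equivalent to $\sigma$. Applying the real even multiplier $(d\sigma/d\sigma_{f_0})^{1/2}$ gives a real $f$ with $\sigma_f=\sigma$.

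By Proposition 9, $f$ generates a factor of $T'$ isomorphic to $T$. The $L^2$ space of this factor is invariant and carries the maximal spectral type of $T'$. Since the spectrum is simple, it is the whole $L^2$ space. Thus $T'$ is isomorphic to $T$. ∎
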